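\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\H{\mathcal{H}}
\def\m{\mathfrak{m}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\an{\mathrm{an}}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Manin--Mumford for regular polynomial automorphisms]{The dynamical Manin--Mumford problem for regular polynomial automorphisms in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

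\begin{document}

\begin{abstract}
We study the periodic points of a regular polynomial automorphism $f$ of $\A^k$ that lie on a given subvariety.

First, we consider curves. We prove that if $\deg f\neq \deg f^{-1}$, which always holds when $k$ is odd, then every algebraic curve contains only finitely many periodic points.

Second, we consider hypersurfaces. If $k\geq 3$ and one of the two indeterminacy sets is a point, we prove that no hypersurface contains a generic sequence of small points. Together, these results solve the dynamical Manin--Mumford and Bogomolov problems for all regular automorphisms in dimension three: every infinite set of periodic points is Zariski dense.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Periodic points on curves}
\subsubsection{Background and motivation}
Raynaud \cite{Raynaud} described the subvarieties of a complex abelian variety in which torsion points are Zariski dense. The dynamical Manin--Mumford problem asks for such a description when torsion points are replaced by the preperiodic points of an algebraic map. The dynamical Bogomolov problem asks the same for points of small canonical height (see \cite{Zhang95}).

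For plane polynomial automorphisms of H\'enon type, these problems are now settled. Dujardin and Favre \cite{DF} proved that a curve carries finitely many periodic points unless the Jacobian is an algebraic number whose conjugates all have modulus one. They conjectured that the only exceptional curves are the fixed curves of involutions reversing an iterate. Y.~Zhang \cite{YZhang} extended their finiteness results to marked points and to families of curves, by analogy with the relative Manin--Mumford conjecture. Gauthier and Y.~Zhang \cite{GZ} recently proved the conjecture.

The higher-dimensional counterparts of H\'enon maps are the regular automorphisms of Sibony \cite{Sibony}. They have canonical heights \cite{Kawaguchi}, their periodic points are Zariski dense, and generic sequences of small points equidistribute \cite{Lee}. This paper treats the Manin--Mumford and Bogomolov problems for them.

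\subsubsection{Dynamical settings and main result}
Let $f$ be a polynomial automorphism of $\A^k$ with $d_\pm:=\deg f^{\pm1}\geq2$. Let $I^\pm$ be the indeterminacy set of $f^{\pm1}$, which lies in the hyperplane at infinity $H_\infty\subset\P^k$. We say that $f$ is \emph{regular} if $I^+\cap I^-=\emptyset$. There are then positive integers $p,q$ such that
\[
\dim I^-=p-1,\qquad \dim I^+=q-1,\qquad p+q=k,\qquad d_+^p=d_-^q .
\]
In particular, $d_+\neq d_-$ whenever $k$ is odd. An example is $(x,y,z)\mapsto(y+x^2,z+y^2,x)$, for which $d_+=2$ and $d_-=4$. Over a number field, $f$ has a canonical height $\hat h_f\geq0$, which vanishes exactly at the periodic points.

\begin{thm}\label{MainCurve}
Let $f$ be a regular automorphism of $\C^k$ with $d_+\neq d_-$. Then every algebraic curve $C\subset\C^k$ contains only finitely many periodic points of $f$. If $f$ and $C$ are defined over a number field, there is $\varepsilon>0$ such that $\{x\in C(\Qbar)\mid \hat h_f(x)\leq\varepsilon\}$ is finite.
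\end{thm}

No assumption is made on the Jacobian or on the dynamics at infinity. The condition $d_+\ne d_-$ cannot be dropped in any even dimension, as products of reversible H\'enon maps show (see \cite[Proposition 7.1]{DF}).

\subsection{Hypersurfaces and dimension three}
\begin{thm}\label{MainHypersurface}
Let $f$ be a regular automorphism of $\A^k$, $k\geq3$, defined over a number field. Suppose that $I^+$ or $I^-$ is a point. For every irreducible hypersurface $V\subset\A^k_{\Qbar}$, there is $\varepsilon>0$ such that $\{x\in V(\Qbar)\mid\hat h_f(x)\leq\varepsilon\}$ is not Zariski dense in $V$.
\end{thm}

When $k=3$, the hypotheses of both theorems are automatic, and we obtain a complete answer.

\begin{thm}\label{MainThree}
Let $f$ be any regular automorphism of $\C^3$. Then every infinite set of periodic points of $f$ is Zariski dense in $\C^3$. If $f$ is defined over a number field, so is every sequence of distinct points $x_n\in\A^3(\Qbar)$ with $\hat h_f(x_n)\to0$.
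\end{thm}

Thus, in dimension three, the equidistribution theorem of Lee \cite{Lee} applies to every sequence of distinct small points. For $k\geq4$, we leave open the case $d_+=d_-$, subvarieties of intermediate dimension, and hypersurfaces when $p,q\geq2$. We do not treat families of automorphisms.

\subsection{Attraction at infinity and Mahler's method}
\subsubsection{Other related works}
The closest work is \cite{GZ}. There, small points on a plane curve give a relation between the B\"ottcher coordinates of $f$ and $f^{-1}$. An algebraicity criterion of Xie \cite{Xie} then shows that the diagonal copy of the curve does not have a Zariski dense orbit under $f\times f^{-1}$. We take this general scheme from \cite{GZ}, and the specialization argument from \cite{DF}.

Xie's criterion requires an orbit that approaches a point as fast as its height grows. In the plane this is automatic, since $I^\pm$ are superattracting points. When $p\geq2$, the map $f$ induces on $I^-$ an endomorphism of positive entropy, and a branch of a curve may approach a periodic point of $I^-$ much more slowly. A related difficulty occurs for regular polynomial endomorphisms of the plane, where the theorem of Dujardin, Favre and Ruggiero \cite{DFR} requires a point at infinity that is not eventually superattracting. See also \cite{GT} for general endomorphisms, and \cite{JXZ} for cyclotomic periodic points of automorphisms.

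\subsubsection{Strategy}
The main new step is Theorem~\ref{attraction}: if a curve has many small points, then the branches at infinity of its $n$-th image approach $I^-$ with order $d_+^{\,n-o(n)}$. If they were slower, we would obtain a subvariety of $I^-$ whose measure of maximal entropy is a limit of harmonic measures, and an entropy estimate rules this out. The statement is reminiscent of Lopes's characterization of polynomials \cite{Lopes}.

The loss $o(n)$ prevents us from applying Xie's criterion. We use instead Mahler's method (see \cite{Nishioka}) with auxiliary polynomials of subexponential degree. We conclude by a zero estimate in the spirit of Masser and W\"ustholz \cite{MW}, which is where $d_+\neq d_-$ enters. For hypersurfaces, we build a substitute for the missing B\"ottcher coordinate from the Manin--Mumford theorem for tori.

\subsection{Outline}
Section~\ref{SecGreen} draws the first consequences of small points. Section~\ref{SecAttraction} proves the attraction theorem, and Section~\ref{SecZero} the zero estimate. Sections~\ref{SecCurves} and~\ref{SecHyper} construct the auxiliary polynomials for curves and for hypersurfaces. The main theorems are deduced in Section~\ref{SecProofs}.

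\section{Green functions and small points}\label{SecGreen}
\subsection{Notations}
Put $d:=d_+$ and let $F$ be the homogeneous part of degree $d$ of $f$. By \cite[\S2]{Sibony}, $f$ extends to a morphism of $\P^k\setminus I^+$ into itself, with $f^*H_\infty=dH_\infty$ and $f(H_\infty\setminus I^+)=I^-$. Hence $I^-$ is irreducible, and $f_\infty:=f|_{I^-}$ is an endomorphism polarized by $\O(1)$. The iterates of $f$ are regular, with the same indeterminacy sets. We set
\[
\lambda:=d_+^p=d_-^q,\qquad f_1:=f^p,\qquad f_2:=f^{-q},\qquad \Phi:=f_1\times f_2 .
\]

Except in \S\ref{SecSpecial}, everything is defined over a totally imaginary number field $\K$, which we enlarge whenever needed. For a place $v$, put $n_v=[\K_v:\Q_v]/[\K:\Q]$. Analytifications are taken over $\C_v$. A sequence in a variety is \emph{generic} if each proper subvariety contains finitely many of its terms, and \emph{small} if $\hat h_f$ tends to $0$ along it.

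Let $G_v^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|_v$, so that $\hat h_f=\sum_vn_v(G_v^++G_v^-)$. By \cite[Theorems A and B]{Kawaguchi}, we have $\max(G_v^+,G^-_v)=\log^+\|\cdot\|_v+O(1)$, with no error term at places of good reduction. Therefore
\begin{equation}\label{growth}
\log^+\|f^n\|_v=\max\big(d_+^nG_v^+,\,d_-^{-n}G_v^-\big)+O(1)\qquad(n\in\Z),
\end{equation}
uniformly in $n$, with no error term for almost all $v$.

The same applies to discrete valuations that are trivial on $\K$. Let $z$ be a rational map from a normal variety to $\A^k$, with a pole along a prime divisor $E$. There are $g^\pm(E)\geq 0$ such that the pole order of $f^n\circ z$ along $E$ is
\begin{equation}\label{poles}
\max\big(d_+^ng^+(E),\,d_-^{-n}g^-(E)\big)\qquad(n\in\Z).
\end{equation}
This is a positive integer for every $n$, so $g^\pm(E)$ are positive rational numbers. For large $n$ the pole order is multiplied by $d$ at each step. Hence, for large $n$, the map $f^n\circ z$ sends the generic point of $E$ outside $I^+$, and then into $I^-$.

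Put $G_{F,v}:=\lim d^{-n}\log\|F^n\|_v$. A \emph{form} is a homogeneous polynomial on $\A^k$. For a form $P$ of degree $N$, set
\[
\|P\|_v:=|P|_v\,e^{-NG_v^+}.
\]
The telescoping series defining $G_v^+$ converges uniformly near $I^-$. So $\|P\|_v$ extends continuously to $(\P^k\setminus I^+)^\an_v$, with value $|P(x)|_ve^{-NG_{F,v}(x)}$ at $[x]\in H_\infty$. On $I^-$ this is the canonical metric of $f_\infty$.

\subsection{Subvarieties with many small points}
Let $V$ be a normal projective variety and $z\colon V\to\P^k\setminus I^+$ a finite morphism whose image is not contained in $H_\infty$. Put $D:=z^*H_\infty$, $z_n:=f^n\circ z$ and $G_v:=G_v^+\circ z$.

Since $z_1^*H_\infty=dD$, we have $\log^+\|z_1\|=d\log^+\|z\|+O(1)$. By \eqref{growth}, this gives $G_v^-\circ z\leq G_v+O(1)$, and thus
\begin{equation}\label{uniform}
\log^+\|z_n\|_v=d^nG_v+O(1)\qquad(n\geq0),
\end{equation}
uniformly in $n$, with no error term for almost all $v$. So the $G_v$ define a semipositive adelic metric $\overline D$ on $\O(D)$, whose height is non-negative.

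\begin{prop}\label{small}
Suppose that $z(V)\cap\A^k$ contains a generic small sequence.
\begin{enumerate}
\item Let $\beta$ be the maximum of $g^-(E)/g^+(E)$ over the components $E$ of $D$. Then $G_v^-\circ z\leq\beta G_v$ for all $v$.
\item If $V$ is a curve, then $G_v$ is harmonic on $\{0<G_v<\infty\}$ for all $v$, and every point of $D$ has height zero for $\overline D$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For large $n$, the coordinates of $f^{-n}\circ z$ have poles bounded by $\beta d_-^nD$, by \eqref{poles}. Hence
\[
\max\big(d_+^{-n}\log^+\|f^n\circ z\|_v,\ \beta^{-1}d_-^{-n}\log^+\|f^{-n}\circ z\|_v\big)
\]
defines a semipositive adelic metric on $\O(D)$ with non-negative height. By \eqref{growth}, these functions converge uniformly to $\Gamma_v:=\max(G_v,\beta^{-1}G_v^-\circ z)$, and equal it for almost all $v$.

Our sequence is small for both $\overline D$ and the limit metric. By Zhang's inequality \cite[Theorem 1.10]{Zhang95}, $V$ has height zero for both. By Yuan's equidistribution theorem \cite{Yuan}, they have the same Monge--Amp\`ere measure at each place. Two semipositive metrics on an ample line bundle with the same measure are proportional \cite{YZ}. So $\Gamma_v-G_v$ is a constant $c_v\geq0$, and the small sequence gives $\sum n_vc_v=0$.

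(2) Write $D=\sum a_b\,b$. The induction formula \cite{CLT} reads
\[
0=\overline D^2=\sum_ba_bh_{\overline D}(b)+\sum_vn_v\int G_v\,c_1(\overline D)_v .
\]
All the terms are non-negative, so they all vanish.
\end{proof}

\section{Attraction rates at infinity}\label{SecAttraction}
In this section $V=C$ is a curve satisfying the hypothesis of Proposition~\ref{small}. We write $D=\sum a_b\,b$ and call the points $b$ \emph{branches}. We assume that $z(b)\in I^-$ for all $b$. By Proposition~\ref{small}(2), these points are preperiodic for $f_\infty$.

Let $\tau_{b,n}$ be the order at $b$ of the pullback by $z_n$ of the maximal ideal of $z_n(b)\in\P^k$. It is non-decreasing in $n$, and $1\leq\tau_{b,n}\leq a_bd^n$.

\begin{thm}\label{attraction}
For every branch $b$, we have $\lim_{n\to\infty}\tau_{b,n}^{1/n}=d$.
\end{thm}

\subsection{Potential theory on the curve}
We refer to \cite{Thuillier} for potential theory on Berkovich curves. Let $\Omega_v:=\{G_v>0\}\subset C_v^\an$, branches included. Two branches are \emph{linked} if they lie in the same component of $\Omega_v$ for some $v$. Fix a class $\B$ of the equivalence relation generated by links, and discard the components of $\Omega_v$ that do not meet $\B$. From now on, all branches belong to $\B$, and $a:=\max a_b$.

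Choose a local parameter $t_b\in\K(C)$ at $b$. By Proposition~\ref{small}(2),
\begin{equation}\label{robin}
G_v=-a_b\log|t_b|_v+\kappa_{b,v}+o(1)\ \text{ at }b,\qquad\sum_vn_v\kappa_{b,v}=0 .
\end{equation}
For a form $P$ of degree $N$, let
\[
\nu_{b,n}(P):=\ord_b(P\circ z_n)+Na_bd^n\in[0,\infty],\qquad \nu_n(P):=\max_b\nu_{b,n}(P).
\]
The function $\log\|P\|_v\circ z_n$ is subharmonic on $\Omega_v$. By \eqref{uniform}, it is bounded above by a constant $c_v(P)$ that is independent of $n$ and is zero for almost all $v$. If $P\circ z_n\neq0$, it equals $\nu_{b,n}(P)\log|t_b|_v+\phi_{b,v}+o(1)$ at $b$, and
\begin{equation}\label{leading}
\sum_vn_v\phi_{b,v}=0
\end{equation}
by \eqref{robin} and the product formula.

\begin{lem}\label{linked}
For every form $P$ there is $c>0$ such that $\nu_n(P)\leq c\,(\nu_{b,n}(P)+1)$ for all $n$ and $b$.
\end{lem}
\begin{proof}
We use the Green matrix of adelic capacity theory \cite{Rumely}. Let $g_{b,v}$ be the Green function of $\Omega_v$ with pole at $b$. Put $\Gamma_{bb'}:=\sum_vn_vg_{b',v}(b)$ for $b'\neq b$, and $\Gamma_{bb}:=\sum_vn_v\lim_b(g_{b,v}+\log|t_b|_v)$. These sums are finite, since for almost all $v$ the set $\Omega_v$ is the disjoint union of the residue disks of the branches. For $b\neq b'$ we have $\Gamma_{bb'}\geq0$, with strict inequality if $b$ and $b'$ are linked.

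We may assume $P\circ z_n\neq0$. The maximum principle gives
\[
\log\|P\|_v\circ z_n+\sum_{b'}\nu_{b',n}(P)g_{b',v}\leq c_v(P).
\]
Evaluating at $b$, summing over $v$ and using \eqref{leading}, we get $\sum_{b'}\Gamma_{bb'}\nu_{b',n}(P)\leq\sum_vn_vc_v(P)$. This bounds $\nu_{b',n}(P)$ linearly in terms of $\nu_{b,n}(P)$ when $b'$ is linked to $b$. We conclude by following a chain of links.
\end{proof}

For $\rho\geq0$, let $\sigma_{v,\rho}$ be the average, with weights $a_b$, of the harmonic measures of $\Omega_v\cap\{G_v>\rho\}$ seen from the branches. It is a probability measure on $\{G_v=\rho\}$.

\begin{lem}\label{jensen}
Let $P$ be a form.
\begin{enumerate}
\item If $\nu_{b,n}(P)\geq A$ for all $b$, then on $\Omega_v\cap\{G_v\geq\rho\}$ we have
\[
\|P\|_v\circ z_n\leq e^{-A(G_v-\rho)/a}\sup_{\overline{\Omega}_v\cap\{G_v=\rho\}}\|P\|_v\circ z_n .
\]
\item If $P\circ z_n\ne0$ and the numbers $\rho_v\geq0$ are almost all zero, then
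\[
\sum_vn_v\int\log\|P\|_v\circ z_n\,d\sigma_{v,\rho_v}\geq-\nu_n(P)\sum_vn_v\rho_v .
\]
\end{enumerate}
\end{lem}
\begin{proof}
The function $\log\|P\|_v\circ z_n+AG_v/a$ is subharmonic on $\Omega_v$, which proves (1). For (2), the Poisson--Jensen formula gives
\[
\Big(\sum_ba_b\Big)\int\log\|P\|_v\circ z_n\,d\sigma_{v,\rho}\geq\sum_b\big(a_b\phi_{b,v}+\nu_{b,n}(P)(\kappa_{b,v}-\rho)\big),
\]
where we dropped the non-negative contribution of the other zeros of $P\circ z_n$. Sum over $v$ and use \eqref{robin} and \eqref{leading}.
\end{proof}

\subsection{An entropy estimate}
Let $Y\subset\P^{k-1}_\C$ be irreducible. Let $g$ be an endomorphism of $Y$ polarized by $\O(1)$, with topological degree $d_t$ and equilibrium measure $\mu$. Recall that $g^*\mu=d_t\mu$, and that $\mu$ gives no mass to proper subvarieties. For an integer $M\geq1$ and $x\in Y$, let $\Pi(x)$ be the orthogonal projection of $(\C^k)^{\otimes M}$ onto the $M$-th tensor power of the line $x$. Put
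\[
\Pi_m(x):=\Pi(x)\otimes\Pi(gx)\otimes\dots\otimes\Pi(g^{m-1}x).
\]

\begin{lem}\label{entropy}
For every $\eta>0$ there is $M$ such that, for all $m\geq1$ and all nonzero orthogonal projections $\pi$ of $(\C^k)^{\otimes Mm}$,
\[
\int\log\Tr(\pi\Pi_m)\,d\mu\leq\log\operatorname{rank}\pi-m(\log d_t-\eta).
\]
\end{lem}
\begin{proof}
Let $\Theta(x)\in[1,d_t]$ be the operator norm of $\sum_{gx'=x}\Pi(x')$. For $\mu$-almost every $x$ the $d_t$ preimages are distinct, so their tensor powers become orthogonal as $M\to\infty$. Hence we can choose $M$ with $\int\log\Theta\,d\mu\leq\eta$. Put
\[
T_m:=\int\frac{\Pi_m}{\prod_{j=1}^m\Theta\circ g^j}\,d\mu .
\]
Averaging the integrand over the fibers of $g$ gives $T_m\leq d_t^{-1}\,\mathrm{Id}\otimes T_{m-1}$ as Hermitian operators. Therefore $\Tr(\pi T_m)\leq d_t^{-m}\operatorname{rank}\pi$. We conclude by concavity of the logarithm and invariance of $\mu$.
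\end{proof}

\subsection{Proof of Theorem~\ref{attraction}}
Put $\tau_n:=\min_b\tau_{b,n}$, and suppose that $\liminf\tau_n^{1/n}<d$.

\textbf{Step 1: Choice of a typical slow limit.}
Put $\omega_n:=\log(d^n/\tau_n)$, so that $\omega_0\leq0$ and $\omega_{n+1}\leq\omega_n+\log d$. There is $\delta>0$ with $\omega_n\geq2\delta n$ for infinitely many $n$. For such $n$, let $n'<n$ be the last index with $\omega_{n'}\leq\delta n$. Then $n-n'\to\infty$, we have $\omega_j>\delta n$ for $n'<j\leq n$, and the mean of $\log(\tau_{j+1}/\tau_j)$ over $[n',n)$ is at most $\log d-\delta$.

Let $\mathbf m$ be a cluster value of the uniform probability measures on these intervals, on the compact space of ultrafilters of $\N$. It is invariant under the shift $S$. For an ultrafilter $U$ and a form $P$ over $\Qbar$, set
\[
\theta_m(U):=\lim_U\log\frac{\tau_{n+m}}{\tau_n},\qquad w_U(P):=\lim_U\frac{\nu_n(P)}{\tau_n}.
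\]
These are continuous functions of $U$ with values in $[0,\infty]$. We have $\theta_m=\sum_{j<m}\theta_1\circ S^j$ and $\int\theta_1\,d\mathbf m\leq\log d-\delta$. For almost every $U$, all the $\theta_m(U)$ are finite and $\lim_U\tau_n/d^n=0$. We consider only such $U$.

The polynomial $P\circ f-P\circ F$ has degree less than $d\deg P$. So $\nu_{b,n+1}(P)$ and $\nu_{b,n}(P\circ F)$ are equal unless both are at least $d^n$. It follows that
\begin{equation}\label{shift}
w_U(P\circ F^j)=e^{\theta_j(U)}\,w_{S^jU}(P).
\end{equation}
By Lemma~\ref{linked}, $w_U(P)=\infty$ if and only if $\lim_U\nu_{b,n}(P)/\tau_n=\infty$ for any one $b$. Hence the forms with $w_U(P)=\infty$ are the homogeneous elements of the prime ideal of a subvariety $Y_U\subset H_\infty$. Forms vanishing on $I^-$ satisfy $P\circ F=0$, so $Y_U\subset I^-$. By \eqref{shift}, $Y_{SU}=f_\infty(Y_U)$.

There are countably many forms and subvarieties over $\Qbar$. By Poincar\'e's recurrence theorem and Birkhoff's ergodic theorem, we can therefore fix $U$ with the following properties.
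\begin{enumerate}
\item[(a)] The variety $Y:=Y_U$ is fixed by some iterate $g:=f_\infty^\ell$.
\item[(b)] We have $\lim_m\theta_m(U)/m\leq\log d-\delta$.
\item[(c)] For every form $P$, the upper density of $\{j\mid A<w_{S^jU}(P)<\infty\}$ tends to $0$ as $A\to\infty$.
\end{enumerate}
Write $w:=w_U$ and $\theta_m:=\theta_m(U)$.

As $z(b)$ is preperiodic, $z_n(b)$ equals a fixed point $c_b$ of $\P^k$ for $U$-almost all $n$, and $c_b\in Y$. Choose $b$ with $\tau_{b,n}=\tau_n$ for $U$-almost all $n$. The maximal ideal of $c_b$ is generated by linear forms and by an equation of $H_\infty$, whose order $a_bd^n$ exceeds $\tau_n$. So some linear form vanishing at $c_b$ has finite $w$. Hence $s:=\dim Y\geq1$.

\textbf{Step 2: Limit measures.}
Fix an archimedean place $v_0$, and drop it from the notation. For $r>0$, put
\[
\sigma_r:=\lim_U\,(z_n)_*\sigma_{v_0,r/\tau_n}.
\]
At every place $v$, the images under $z_n$ of the sets $\Omega_v\cap\{G_v=r/\tau_n\}$ accumulate along $U$ only on $Y_v^\an$. Indeed, the equations of $Y$ in $H_\infty$ tend to zero there by Lemma~\ref{jensen}(1), and so does the equation of $H_\infty$ because $d^n/\tau_n\to\infty$. In particular, $\sigma_r$ is a probability measure on $Y(\C)$. We record three properties.

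(i) \emph{If $P$ is a form over $\K$, nonzero on $Y$, with $\sup_Y\|P\|_v\leq1$ for $v\neq v_0$, then $\int\log\|P\|\,d\sigma_r\geq-r\,w(P)$.} Apply Lemma~\ref{jensen}(2) with $\rho_{v_0}=r/\tau_n$, with $\rho_v=\epsilon/\tau_n$ at the finitely many other places where $c_v(P)\neq0$, and with $\rho_v=0$ elsewhere. Pass to the limit along $U$, and then let $\epsilon\to0$.

(ii) \emph{If $P_1,\dots,P_l$ are complex forms of the same degree, then $\int\log\sum\|P_i\|^2d\sigma_r$ is non-increasing in $r$.} Indeed, the maximum of $\log\sum\|P_i\|^2$ and a constant is continuous, and its pullback by $z_n$ is subharmonic on $\Omega_{v_0}$.

(iii) \emph{If a complex form $P$ vanishes on $Y$ to order at least $A$ at every $c_b$, then $\|P\|\leq e^{-rA/a}\sup_Y\|P\|$ on the support of $\sigma_r$.} Indeed, $\nu_{b,n}(P)\geq A\tau_n$ for $U$-almost all $n$. Apply Lemma~\ref{jensen}(1) with $\rho=\epsilon/\tau_n$, pass to the limit along $U$, and let $\epsilon\to0$.

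\textbf{Step 3: Equidistribution.}
Let $\mu$ be the equilibrium measure of $g$ on $Y(\C)$. Since $Y$ has canonical height zero, Yuan's volume estimate and Minkowski's theorem give the following (see \cite[Lemma 3.3 and the proof of Theorem 3.1]{Yuan}). For every continuous function $\psi$ on $Y(\C)$ and every $\epsilon>0$, there are $T\geq1/\epsilon$ and a form $P$ over $\K$, nonzero on $Y$, such that on $Y$
\[
\log\|P\|\leq T\Big(\psi-\int\psi\,d\mu+\epsilon\Big),\qquad \|P\|_v\leq1\quad(v\neq v_0).
\]
On $Y$ we have $\|P\circ F^{\ell j}\|_v=\|P\|_v\circ g^j$. Applying (i) to $P\circ F^{\ell j}$, we get
\begin{equation}\label{equi}
\int\psi\circ g^j\,d\sigma_r\geq\int\psi\,d\mu-2\epsilon\qquad\text{whenever}\quad r\,w(P\circ F^{\ell j})\leq1 .
\end{equation}
In particular $\sigma_r\to\mu$ as $r\to0$. By (ii) and upper semicontinuity,
\begin{equation}\label{submean}
\int\log\sum\|P_i\|^2\,d\sigma_r\leq\int\log\sum\|P_i\|^2\,d\mu\qquad(r>0).
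\end{equation}

\textbf{Step 4: Contradiction.}
The map $g$ has topological degree $d^{\ell s}$. Let $M$ be given by Lemma~\ref{entropy} for $\eta=\delta/2$. Put $\psi([x]):=\log|x|-G_F(x)$, where $|\cdot|$ is the Hermitian norm. Fix $\epsilon>0$, and let $P$ be as in Step 3.

By (a) and (c), there is $A_0$ such that, for large $m$, we have $w_{S^{\ell j}U}(P)\leq A_0$ for all but $\epsilon m$ of the indices $j<m$. Put $r:=A_0^{-1}e^{-\theta_{\ell m}}$. By \eqref{shift} and \eqref{equi},
\begin{equation}\label{sum}
\sum_{j<m}\int\psi\circ g^j\,d\sigma_r\geq m\int\psi\,d\mu-m\epsilon(2+\osc\psi).
\end{equation}
For $x$ in the cone over $Y$ with $G_F(x)=0$, set
\[
\Xi(x):=\bigotimes_{j<m}(F^{\ell j}x)^{\otimes M}\in\H:=(\C^k)^{\otimes Mm}.
\]
Then $\log|\Xi|=M\sum_{j<m}\psi\circ g^j$. For $\xi\in\H$, the function $P_\xi:=\langle\Xi,\xi\rangle$ is the restriction of a form, and $\|P_\xi\|=|\langle\Xi,\xi\rangle|$.

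Let $A:=\lceil a(Mm\osc\psi+\log2)/r\rceil$. Let $\H'$ be the space of those $\xi$ for which $P_\xi$ vanishes on $Y$ to order at least $A$ at every $c_b$. Let $\pi$ be the orthogonal projection onto $\H'^\perp$. Its rank is $O(A^s)$, so (b) gives
\[
\log\operatorname{rank}\pi\leq s\ell m(\log d-\delta)+o(m).
\]
By (iii) and the choice of $A$, we have $|\Xi-\pi\Xi|\leq\frac12|\Xi|$ on the support of $\sigma_r$. Hence $|\pi\Xi|\geq\frac12|\Xi|$ there. Apply \eqref{submean} to the components of $\pi\Xi$, and then use \eqref{sum}. We obtain
\[
\int\log\frac{|\pi\Xi|^2}{|\Xi|^2}\,d\mu\geq-\log4-2Mm\epsilon(2+\osc\psi).
\]
The integrand is $\log\Tr(\pi\Pi_m)$. By Lemma~\ref{entropy}, the left-hand side is at most $-s\ell m\delta+m\delta/2+o(m)$. Letting $m\to\infty$ gives $\delta/2\leq2M\epsilon(2+\osc\psi)$. This is false for small $\epsilon$, because $M$ does not depend on $\epsilon$.\qed

\section{A zero estimate}\label{SecZero}
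In this section $d_+\neq d_-$, that is, $p\neq q$. The degree of a subvariety of $\A^k\times\A^k$ is that of its closure in $\P^{2k}$. The letter $c$ denotes positive constants depending only on $f$.

\subsection{Subvarieties of slowly growing degree}
\begin{lem}\label{product}
There are $\epsilon_0>0$ and $J_0$ with the following property. Let $W\subset\A^k\times\A^k$ be irreducible, let $J\geq J_0$, and suppose that $\deg\Phi^j(W)\leq e^{\epsilon_0J}$ for $|j|\leq J$. Then $W=W_1\times W_2$, with $\dim W_1\in\frac kq\Z$ and $\dim W_2\in\frac kp\Z$.
\end{lem}
\begin{proof}
By symmetry we may assume $p<q$. Put $r:=\dim W$ and $\Delta:=e^{\epsilon_0J}$. Let $W_i$ be the closure of the $i$-th projection of $W$, and $r_i$ its dimension. We have $\deg f_i=\lambda$ and $\deg f_i^{-1}=\lambda^{\kappa_i}$, where $\kappa_1=p/q$ and $\kappa_2=q/p$.

Take a smooth projective model of $W$ on which the maps $f_i^j\circ\mathrm{pr}_i$ to $\P^k$ and the maps $\Phi^j$ to $\P^{2k}$ are morphisms for $|j|\leq J$. Let $H_i(j)$ be the pullback of $H_\infty$ by $f_i^j\circ\mathrm{pr}_i$. Consider the nef and effective $\mathbb R$-divisors
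\[
A_i:=\lambda^{-J}H_i(J),\qquad B_i:=\lambda^{-\kappa_iJ}H_i(-J).
\]
By \eqref{poles}, $H_i(j)$ is the coefficientwise maximum of $\lambda^jA_i$ and $\lambda^{-\kappa_ij}B_i$ for $|j|\leq J$. In intersection numbers of nef divisors, we may thus replace $H_i(j)$ by their sum, up to bounded factors.

For $\alpha=(a_1,b_1,a_2,b_2)\in\N^4$ with sum $r$, put $I_\alpha:=A_1^{a_1}B_1^{b_1}A_2^{a_2}B_2^{b_2}$ and
\[
\mathrm{wt}(\alpha):=a_1+a_2-\kappa_1b_1-\kappa_2b_2=r-k\Big(\frac{b_1}q+\frac{b_2}p\Big).
\]
Then $\deg\Phi^j(W)$ is comparable to $\sum_\alpha I_\alpha\lambda^{j\,\mathrm{wt}(\alpha)}$. So $I_\alpha\leq c\Delta$ for all $\alpha$, and $I_\alpha\leq c\eta$ if $\mathrm{wt}(\alpha)\neq0$, where $\eta:=\Delta\lambda^{-J/pq}$. We choose $\epsilon_0$ and $J_0$ so that $\eta$ is small. As $\deg W\geq1$, there is $\alpha^0$ of weight zero with $I_{\alpha^0}\geq1/c$.

No index of weight zero has $b_1=b_1^0\pm1$, since $p/q\notin\Z$. Hence the sequence $B_1^b\cdot(A_1+A_2+B_2)^{r-b}$ is at least $1/c$ at $b=b_1^0$, and at most $c\eta$ at $b=b_1^0\pm1$. By the Khovanskii--Teissier inequalities \cite[\S1.6]{Lazarsfeld}, it is a limit of positive log-concave sequences. So it is at most $c\eta$ for every $b\neq b_1^0$. Thus $I_\alpha\leq c\eta$ unless $(b_1,b_2)=(b_1^0,b_2^0)$.

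For $m=r_1$ and for $m=r-r_2$, the number $H_1(j)^m\cdot H_2(0)^{r-m}$ is a positive integer. Therefore
\[
1\leq c\Delta\lambda^{j(m-kb_1^0/q)}+c\eta\lambda^{2k|j|}\qquad(|j|\leq J).
\]
Take $j=\pm\lfloor J/(4kpq)\rfloor$. If $\epsilon_0$ is small and $J_0$ is large, this forces $m=kb_1^0/q$. Hence $r_1=r-r_2=kb_1^0/q$. So $W=W_1\times W_2$, and $r_2=kb_2^0/p$.
\end{proof}

\subsection{Iterates of a curve}
\begin{prop}\label{zero}
Let $C_0\subset\A^k\times\A^k$ be an irreducible curve, and put $C_n:=\Phi^n(C_0)$. There is no sequence $0\leq\omega_n=o(n)$ with the following property:
\begin{enumerate}
\item[$(*)$] for every $n\geq0$ and every irreducible product $W=W_1\times W_2\supset C_n$, some polynomial of degree at most $e^{\omega_n}\deg W$ vanishes on $C_n$ but not on $W$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $(*)$ holds. Let $\delta_r(n)$ be the logarithm of the least degree of an irreducible subvariety of dimension at most $r$ containing $C_n$, with $\delta_0(n)=\infty$. For $r\geq1$, we have $|\delta_r(n+1)-\delta_r(n)|\leq c$. Call a sequence of intervals $L_i\subset\N$ \emph{$r$-good} if $|L_i|\to\infty$ and $\max_{n\in L_i}(\omega_n+\delta_r(n))=o(|L_i|)$. The intervals $[i,2i]$ are $2k$-good, and no sequence is $0$-good.

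Let $r\geq1$ be minimal such that an $r$-good sequence $L_i$ exists. Put $\epsilon_i:=1+\max_{L_i}(\omega_n+\delta_r(n))$. Choose integers $J_i$ with $\epsilon_i=o(J_i)$ and $J_i=o(|L_i|)$. For each $n$, choose $W(n)$ realizing $\delta_r(n)$. Call $n$ a \emph{break} if $\Phi(W(n))\neq W(n+1)$. At a break with $n,n+1\in L_i$, the intersection of these two varieties contains $C_{n+1}$ and has dimension less than $r$. B\'ezout's inequality then gives $\delta_{r-1}(n+1)\leq c\epsilon_i$.

Suppose that, for infinitely many $i$, every subinterval of $L_i$ of length $4J_i$ contains a break. Then $\delta_{r-1}=O(J_i)$ on these $L_i$, contradicting the minimality of $r$.

So, for large $i$, some subinterval of length $4J_i$ has no break. Let $L_i'$ be its middle half. For $n\in L_i'$, Lemma~\ref{product} with $J=J_i$ shows that $W(n)$ is a product. By $(*)$ and B\'ezout's inequality, $\delta_{r-1}(n)\leq c\epsilon_i$. Thus the sequence $L_i'$ is $(r-1)$-good, again a contradiction.
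\end{proof}

\section{Curves with many small points}\label{SecCurves}
Consider an irreducible curve in $\A^k$ containing a generic small sequence, and let $z\colon C\to\P^k$ be the normalization of its closure. Choose $n_0$ such that $z_1:=f^{n_0}\circ z$ sends all points at infinity into $I^-$, and $z_2:=f^{-n_0}\circ z$ sends them into $I^+$. Then Proposition~\ref{small} and Theorem~\ref{attraction} apply to $(f,z_1)$ and to $(f^{-1},z_2)$. Put
\[
z_{i,n}:=f_i^n\circ z_i,\qquad G_{1,v}:=G_v^+\circ z_1,\qquad G_{2,v}:=G_v^-\circ z_2 .
\]
Let $C_n\subset\A^k\times\A^k$ be the curve parametrized by $(z_{1,n},z_{2,n})$, so that $C_n=\Phi^n(C_0)$.

\subsection{A formal relation at infinity}
By Proposition~\ref{small}(1), there is a branch $b$ such that $a_2G_{1,v}-a_1G_{2,v}\geq0$ for all $v$, where $a_i$ is the pole order of $z_i$ at $b$. These functions have finite values at $b$, whose weighted sum over $v$ is zero by \eqref{robin}. So each value is zero.

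Fix an archimedean place. There the function is harmonic near $b$, hence identically zero near $b$ by the minimum principle. We can therefore choose a holomorphic coordinate $t$ at $b$ such that
\[
G_i=-a_i\log|t|\qquad(i=1,2).
\]
Put $c_{i,n}:=z_{i,n}(b)$. Let $\tau_{i,n}$ be the order at $b$ of the pullback by $z_{i,n}$ of the maximal ideal of $c_{i,n}$. By Theorem~\ref{attraction},
\begin{equation}\label{fast}
\tau_{i,n}=\lambda^ne^{-o(n)}.
\end{equation}

\begin{lem}\label{relation}
For all $i$, $n$ and $A$, there is a holomorphic local equation $\Psi_i$ of $H_\infty$ at $c_{i,n}$ such that $\Psi_i\circ z_{i,n}\equiv t^{a_i\lambda^n}\pmod{t^A}$.
\end{lem}
\begin{proof}
We omit the index $i$, except from $f_i$. Let $x_n$ be a coordinate function of $\A^k$ with the largest modulus at $c_n\in H_\infty$, and put $\phi_n:=t^{a\lambda^n}x_n\circ z_n$. By \eqref{uniform}, the $\phi_n$ are holomorphic and uniformly bounded on a fixed disk, and $|\phi_n(0)|$ is bounded below.

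We have $x_{n+1}\circ f_i=x_n^\lambda U_n$, where $U_n$ is a unit at $c_n$. So $\phi_{n+1}$ is a constant multiple of $\phi_n^\lambda$ modulo $t^{\tau_n}$. Suppose that $\phi_n/\phi_n(0)=1+\gamma t^j+\cdots$ with $\gamma\neq0$ and $0<j<\tau_n$. Then $\phi_{n+J}/\phi_{n+J}(0)=1+\lambda^J\gamma t^j+\cdots$ for all $J$, contradicting Cauchy's estimates. Hence $\phi_n$ is constant modulo $t^{\tau_n}$.

Now write $x_{n+J}\circ f_i^J=x_n^{\lambda^J}U$, with $U$ a unit at $c_n$. A suitable constant multiple of $x_n^{-1}U^{-1/\lambda^J}$ pulls back to $t^{a\lambda^n}(1+O(t^{\tau_{n+J}}))$. It remains to take $J$ large.
\end{proof}

\subsection{The auxiliary polynomial}
\begin{prop}\label{auxcurve}
The curves $C_n$ satisfy property $(*)$ for some $0\leq\omega_n=o(n)$.
\end{prop}
\begin{proof}
Let $C_n\subset W=W_1\times W_2$, and put $r_i:=\dim W_i$ and $\tau:=\min(\tau_{1,n},\tau_{2,n})$. The constants $c,c_0$ below depend only on $f$ and the curve. Let $\mathcal P_i(N)$ be the space of restrictions to $W_i$ of polynomials of degree at most $N$, and $h_i(N)$ its dimension. By Noether normalization and by \cite{Chardin},
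\[
\binom{N+r_i}{r_i}\leq h_i(N)\leq\deg W_i\binom{N+r_i}{r_i}.
\]
Let $(\O_i,\m_i)$ be the completed local ring at $c_{i,n}$ of the closure of $W_i$. Dividing by the $N$-th power of a coordinate that does not vanish at $c_{i,n}$, we map $\mathcal P_i(N)$ to $\O_i$. This map is onto modulo $\m_i^M$ when $N\geq M$.

Given $M$, take $\Psi_i$ from Lemma~\ref{relation} with $A=M\tau$, and put
\[
\mathcal Q:=\big(\O_1/\m_1^M\otimes\O_2/\m_2^M\big)\big/\big(\Psi_1^{a_2}-\Psi_2^{a_1}\big).
\]
Pulling back by $(z_{1,n},z_{2,n})$ gives a homomorphism $\mathcal Q\to\C[t]/(t^{M\tau})$. By Nakayama's lemma,
\[
\dim\mathcal Q\leq\dim\O_1/(\m_1^M,\Psi_1^{a_2})\cdot\dim\O_2/\m_2^M\leq a_2\dim\O_1/(\m_1^M,\Psi_1)\cdot h_2(M).
\]
The subspace $\mathcal P_1(N-1)$ of $\mathcal P_1(N)$ maps into $(\Psi_1)$. So $\dim\O_1/(\m_1^M,\Psi_1)\leq h_1(N)-h_1(N-1)$ for all $N\geq M$. Averaging over $M<N\leq2M$, we obtain
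\[
\dim\mathcal Q\leq c\deg W\cdot M^{r_1+r_2-1}.
\]

An element of $\mathcal P_1(N)\otimes\mathcal P_2(N)$ pulls back to a section of a line bundle on $C$ of degree $c_0N\lambda^n$. Take $M:=\lfloor c_0N\lambda^n/\tau\rfloor+1$. If $N\geq c\deg W\,(c_0\lambda^n/\tau)^{2k}$, with $c$ large enough, then $h_1(N)h_2(N)>\dim\mathcal Q$. So some nonzero element of $\mathcal P_1(N)\otimes\mathcal P_2(N)$ has image zero in $\mathcal Q$. Its pullback vanishes at $b$ to order at least $M\tau>c_0N\lambda^n$, so it vanishes on $C_n$. We conclude by \eqref{fast}.
\end{proof}

\section{Hypersurfaces with many small points}\label{SecHyper}
In this section $k\geq3$ and $I^+$ is a point, so $q=1$, $p=k-1$ and $\lambda=d_-=d^p$. Put $X:=I^-$, and let $\widehat X\subset\A^k$ be the cone over $X$. The map $F$ is finite on $\widehat X$.

\subsection{Unitary subvarieties of the cone}
We call an irreducible subvariety $Y\subset\widehat X$ over $\Qbar$ \emph{unitary} if it satisfies two conditions. First, $Y\dashrightarrow X$ is dominant and generically finite. Second, there is a dense open subset of $X$ such that all the functions $G_{F,v}$ vanish at every point of $Y$ above a preperiodic point of this subset.

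\begin{lem}\label{unitary}
A unitary subvariety has finite orbit under $F$.
\end{lem}
\begin{proof}
Let $\mathcal L$ be an algebraic closure of $\Qbar(X)$. Let $\mathcal T$ be the set of points of $\widehat X(\mathcal L)$ that lie above the tautological point of $X(\mathcal L)$ and have unitary Zariski closure. Let $\mathcal U$ be the group of algebraic functions $r\in\mathcal L^*$ whose values above the preperiodic points of some dense open set are roots of unity. By Kronecker's theorem, $\mathcal T$ is a torsor under $\mathcal U$ if it is not empty.

Preperiodic points are Zariski dense in $X$ \cite{Fakhruddin}, and an irreducible subvariety of a torus with dense torsion points is a torsion coset \cite{Laurent}. So any $\dim X+1$ elements of $\mathcal U$ are multiplicatively dependent. Hence, modulo roots of unity, $\mathcal U$ is a finite-dimensional $\Q$-vector space, and $\mathcal T$ is an affine space over it.

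Extend $f_\infty^*$ to an automorphism $\sigma$ of $\mathcal L$, and put $\Lambda(B):=\sigma^{-1}(F(B))$ for $B\in\mathcal T$. The closure of $\Lambda(B)$ is the image under $F$ of the closure of $B$, so $\Lambda(B)\in\mathcal T$. Since $\Lambda(rB)=\sigma^{-1}(r)^d\Lambda(B)$, the map $\Lambda$ induces an affine bijection.

If $B$ is defined on a normal finite cover $\pi\colon X'\to X$, set
\[
N(B):=\frac1{\deg\pi}\sum_Z|\ord_ZB|\;\big(\pi^*\O(1)^{\dim X-1}\cdot Z\big).
\]
Here $Z$ runs over the prime divisors of $X'$, and $\ord_ZB$ is the least order of a coordinate of $B$. This does not depend on the cover. The point $\Lambda(B)$ is represented by $F(B)$ on the cover $f_\infty\circ\pi$, and $\ord_ZF(B)=d\ord_ZB$. Therefore $N\circ\Lambda=N$.

In affine coordinates, $N$ is a finite sum of absolute values of affine functions. It is proper, because the constants in $\mathcal U$ are roots of unity. So $\Lambda$ preserves a bounded polytope with nonempty interior, and has finite order. Thus $F^\ell(Y)=\zeta Y$ for some $\ell\geq1$ and some root of unity $\zeta$, which proves the lemma.
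\end{proof}

\subsection{The auxiliary polynomial}
\begin{prop}\label{auxhyper}
Let $V\subset\A^k$ be an irreducible hypersurface containing a generic small sequence. Then there is an irreducible subvariety $V_0\subset\A^k\times\A^k$, with both projections nonconstant, such that $\bigcup_{n\geq1}\Phi^n(V_0)$ is not Zariski dense.
\end{prop}
\begin{proof}
Fix an archimedean place, which we drop from the notation. The point $I^+$ is a superattracting fixed point of $f^{-1}$. Choose a linear form $x$, nonzero at $I^+$, such that $x\circ f^{-1}=x^\lambda U$ with $U(I^+)=1$. Then $G_v^-=\log|x|_v+o(1)$ at $I^+$ for all $v$. The B\"ottcher function
\[
\varphi:=x\prod_{j\geq0}(U\circ f^{-j})^{1/\lambda^{j+1}}
\]
satisfies $\varphi\circ f^{-1}=\varphi^\lambda$ and $G^-=\log|\varphi|$ near $I^+$. In particular, $G^-$ is pluriharmonic where it is positive, so $(\ddc G^-)^2=0$.

\textbf{Step 1: The closure of $f^n(V)$ avoids $I^+$ for large $n$.}
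The degree of $f^n(V)$ is the mass of $(\ddc\log^+\|f^n\|)^p$ on $V$. Monge--Amp\`ere masses of locally bounded plurisubharmonic functions of logarithmic growth increase with the growth at infinity \cite[Theorem 1.16]{BEGZ}. By \eqref{growth}, the degree thus lies between the masses associated with $d^nG^+$ and with $d^nG^++\lambda^{-n}G^-$. Hence
\[
\deg f^n(V)=\lambda^n\int_V(\ddc G^+)^p+O(d^{-n}).
\]
Since degrees are integers, $\deg f^{n+1}(V)=\lambda\deg f^n(V)$ for large $n$. This means that the top-degree part of the equation of $f^n(V)$ does not vanish at $I^+$.

\textbf{Step 2: A unitary subvariety.}
Let $z_1\colon\widetilde V\to\P^k\setminus I^+$ be the normalization of the closure of $f^n(V)$, for a fixed large $n$. Each component of $D=z_1^*H_\infty$ maps finitely onto $X$. Let $E$ be a component realizing the maximum in Proposition~\ref{small}(1). Choose $n_0$ such that $z_2:=f^{-n_0}\circ z_1$ sends the generic point of $E$ to $I^+$. If $a_i$ is the pole order of $z_i$ along $E$, then
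\begin{equation}\label{domination}
a_1\,G_v^-\circ z_2\leq a_2\,G_v^+\circ z_1\qquad\text{for all }v.
\end{equation}
After passing to a finite normal cover, unramified along $E$, we may write $x\circ z_2=\xi^{a_2}$, where the rational function $\xi$ has a simple pole along $E$. Let $E^0\subset E$ be a dense open set where $E$ and $\widetilde V$ are smooth, $z_2$ is regular, and $1/\xi$ is a local equation of $E$.

The map $z_1/\xi^{a_1}$ restricts to a map $B\colon E^0\to\widehat X$ lifting $z_1$. Letting a point tend to $y\in E^0(\Qbar)$ in \eqref{domination} gives $G_{F,v}(B(y))\geq0$ for all $v$. The weighted sum of these numbers is the canonical height of $z_1(y)$ for $f_\infty$. So they all vanish when $z_1(y)$ is preperiodic, and the closure of $B(E^0)$ is unitary.

By Lemma~\ref{unitary}, the union $Y$ of its forward images under $F$ is algebraic. It does not contain the origin, since $G_F\geq0$ on it. Its components are generically finite over $X$, so they are not tangent to the Euler vector field. Hence there is a polynomial $P$ on $\A^k$ that vanishes on $Y$, satisfies $P(0)=1$, and whose Euler derivative is not identically zero on any component of $Y$.

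\textbf{Step 3: Approximation to exponential order.}
Put $z_{i,n}:=f_i^n\circ z_i$ and $u:=\xi\cdot((\varphi/x)\circ z_2)^{1/a_2}$, so that $\varphi\circ z_{2,n}=u^{a_2\lambda^n}$. We view $u$ both as a meromorphic function near $E^0(\C)$ and as an element of the completion $\mathbb L$ of $\K(\widetilde V)$ along $E$. The map $B_n:=z_{1,n}/u^{a_1\lambda^n}$ restricts to $F^{pn}\circ B$ on $E^0$. We claim that
\begin{equation}\label{approx}
\ord_EP(B_n)\geq\lambda^{n-1}\qquad(n\geq1).
\end{equation}

Suppose that this order is a finite number $j$. Repelling periodic points of $f_\infty$ are Zariski dense in $X$: this is classical for $k=3$, and in general we apply \cite{DNT} to a desingularization. So we can choose $y\in E^0$ such that $\xi^jP(B_n)$ is nonzero at $y$, the map $z_{1,n}\colon E\to X$ is \'etale at $y$, and $c:=z_{1,n}(y)$ is a smooth repelling periodic point of $X$. Let $\ell$ be its period.

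The map $f$ pulls back the ideal of $X$ into that of $H_\infty$, and $f^*H_\infty=dH_\infty$. So the eigenvalues of $f^\ell$ at $c$ in the directions normal to $X$ vanish. The local stable manifold $\Sigma$ of $c$ in $\P^k$ is therefore a smooth surface transverse to $X$. Its preimage $\gamma:=z_{1,n}^{-1}(\Sigma)$ is a smooth curve through $y$, transverse to $E$.

Since orbits in $\Sigma$ converge exponentially to $c$, the B\"ottcher product for $f^\ell$ converges on $\Sigma$. It gives $G^+=\log|\psi|$ on $\Sigma$, where $\psi$ is a unit times a linear form that is nonzero at $c$. The function $\phi:=\psi(z_{1,n})/u^{a_1\lambda^n}$ is holomorphic on $\gamma$. By \eqref{domination} we have $|\phi|\geq1$, and $\log|\phi(y)|=\lambda^nG_F(B(y))=0$. So $\phi$ is constant.

Consequently, $B_n|_\gamma$ is the composition of $z_{1,n}$ with a holomorphic map $\Sigma\to\C^k$. The maximal ideal of $c$ in $\Sigma$ is generated by the ideal of $X$. Its pullback to $\gamma$ has order at least the pole order of $f^{pn-1}\circ z_1$, which is $a_1\lambda^n/d\geq\lambda^{n-1}$. As $P(B_n(y))=0$, we get $j\geq\lambda^{n-1}$, proving \eqref{approx}.

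By the choice of $P$, Hensel's lemma applies to the polynomial $w\mapsto P(wB_n)$. It gives a root $w_n\in\mathbb L$ with $\ord_E(w_n-1)\geq\lambda^{n-1}$. Put $\rho_n:=u^{a_1\lambda^n}/w_n$. If $P_i$ is the homogeneous part of degree $i$ of $P$, and $\delta:=\deg P$, then
\begin{equation}\label{integral}
\rho_n^\delta+P_1(z_{1,n})\rho_n^{\delta-1}+\dots+P_\delta(z_{1,n})=0 .
\end{equation}

\textbf{Step 4: Counting conditions.}
Choose $s$ with $Q:=\lambda^s>\delta^2$. For $n\geq1$, put $\varrho_j:=\rho_{n+sj}$ and $\eta_j:=\varrho_{j+1}/\varrho_j^Q-1$. Then $\ord_E\eta_j\geq Q^j\lambda^{n-1}$, and
\begin{equation}\label{telescope}
T:=u^{a_1\lambda^n}=\varrho_0\prod_{j\geq0}(1+\eta_j)^{1/Q^{j+1}}.
\end{equation}
Complete $1/\varphi$ to local coordinates $(1/\varphi,\chi_1,\dots,\chi_{k-1})$ at $I^+$. Along $z_{2,n}$, each of them has order at least $\lambda^{n-1}$, and $\varphi^{a_1}=T^{a_2}$.

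Let $M\geq N$ be integers. The constants $c$ below do not depend on $n$, $N$ or $M$. A polynomial $R(x',x'')$ on $\A^k\times\A^k$, of degree at most $N$ in each group of variables, has an expansion
\[
R=\sum_{i\geq0,\ \mathbf m\in\N^{k-1}}R_{i,\mathbf m}(x')\,\varphi^{N-i}\chi^{\mathbf m},\qquad\deg R_{i,\mathbf m}\leq N .
\]
Evaluate it at $(z_{1,n},z_{2,n})$. Write $\varphi^{N-i}=\varphi^{i_0}T^{a_2l}$ with $0\leq i_0<a_1$, and expand $T^{a_2l}$ by \eqref{telescope} as $\varrho_0^{a_2l}$ times a power series in the $\eta_j$. Discard the terms with $i+|\mathbf m|\geq M$, and those containing a monomial $\prod\eta_j^{m_j}$ with $\sum m_jQ^j\geq M$. Each discarded term has order at least $(M-cN)\lambda^{n-1}$.

What remains is a combination of at most $a_1M^{k-1}$ expressions $\varphi^{i_0}\chi^{\mathbf m}$. The coefficient of each is a polynomial in $z_{1,n}$ and $\varrho_0^{\pm1},\dots,\varrho_J^{\pm1}$, where $J:=\lfloor\log_QM\rfloor+1$. Multiply it by $\varrho_0^{a_2M}\prod_{j<J}\varrho_j^{Q\lfloor M/Q^j\rfloor}$. Giving $\varrho_j$ the weight $Q^j$, we get a polynomial of weighted degree at most $cMJ$.

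Since $z_{1,n+sj}$ is a polynomial of degree $Q^j$ in $z_{1,n}$, the equations \eqref{integral} reduce this polynomial to one of degree less than $\delta$ in each $\varrho_j$, without raising its weighted degree. The coefficients of the reduced polynomials are linear forms in $R$ that do not depend on $n$. Their number is at most
\[
c\,M^{k-1}\delta^{J+1}(MJ)^k=O\big(M^{2k-1/2}(\log M)^k\big),
\]
whereas $R$ has $\binom{N+k}k^2$ coefficients.

Take $M=c_1N$, with $c_1$ a large fixed integer, and then take $N$ large. We find $R\neq0$ such that
\[
\ord_ER(z_{1,n},z_{2,n})\geq(c_1-c)N\lambda^{n-1}\qquad\text{for all }n\geq1 .
\]
On the other hand, by \eqref{poles}, the polar divisor of $R(z_{1,n},z_{2,n})$ on $\widetilde V$ is at most $cN\lambda^nD$. If this rational function is nonzero, its order along $E$ is thus at most $cN\lambda^n$. For $c_1$ large, it must therefore vanish for all $n\geq1$. We take for $V_0$ the image of $(z_1,z_2)$ in $\A^k\times\A^k$.
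\end{proof}

\section{Proofs of main theorems}\label{SecProofs}
\subsection{The number field cases of Theorems~\ref{MainCurve} and~\ref{MainHypersurface}}
If one of the statements about small points fails, then an irreducible curve or hypersurface contains a generic small sequence, because there are only countably many subvarieties over $\Qbar$. For a curve, Propositions~\ref{auxcurve} and~\ref{zero} contradict each other.

For a hypersurface, we may assume that $I^+$ is a point, replacing $f$ by $f^{-1}$ if necessary. Let $V_0$ be given by Proposition~\ref{auxhyper}. The Zariski closures of the sets $\bigcup_{n\geq N}\Phi^n(V_0)$ stabilize to a proper subvariety, whose components are permuted by $\Phi$. Each component $W$ contains some $\Phi^n(V_0)$, so both of its projections have positive dimension. The degrees of the $\Phi^j(W)$ are bounded, so Lemma~\ref{product} gives $W=W_1\times W_2$ with $\dim W_1\in k\Z$ and $\dim W_2\in\frac k{k-1}\Z$. Both dimensions must then be $k$, a contradiction.

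\subsection{The number field case of Theorem~\ref{MainThree}}
When $k=3$, we have $\{p,q\}=\{1,2\}$. So $d_+\neq d_-$ and one of $I^\pm$ is a point. Suppose that a small sequence of distinct points lies in a proper subvariety. Then some subsequence is generic in an irreducible curve or surface over $\Qbar$. This contradicts what was just proved.

\subsection{Periodic points over $\C$}\label{SecSpecial}
We follow \cite[\S5]{DF}. Let $V\subset\C^k$ be a curve, with $d_+\neq d_-$, or a surface, with $k=3$. Suppose that $V$ contains infinitely many periodic points. Choose a finitely generated $\Qbar$-algebra $\mathcal R\subset\C$ over which $f$, $f^{-1}$ and $V$ are defined. After localizing, we may assume that every fiber $f_s$ over $S:=\operatorname{Spec}\mathcal R$ is regular of degrees $d_\pm$, and that $\dim V_s\leq\dim V$.

For a discrete valuation centered on $S$, the map $f$ has good reduction, so its periodic points are integral by \eqref{growth}. By the valuative criterion, the affine scheme $\Fix(f^n)$ is thus finite over $S$.

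Fix $s\in S(\Qbar)$. Choose a valuation ring of the algebraic closure of $\operatorname{Frac}\mathcal R$ that is centered at $s$ and has residue field $\Qbar$. The periodic points of $f$ on $V$ reduce to periodic points of $f_s$ on $V_s$. The number of fixed points of $f^n$ reducing to a given point $x$ is at most the multiplicity of $x$ as a fixed point of $f_s^n$. Since $x$ is an isolated fixed point of every iterate that fixes it, these multiplicities are bounded independently of $n$, by the theorem of Shub and Sullivan \cite{SS}.

So reduction is finite-to-one on periodic points, and $V_s$ contains infinitely many periodic points of $f_s$. This contradicts the number field case, and completes the proofs of Theorems~\ref{MainCurve} and~\ref{MainThree}.\qed

\end{document}
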